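\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{define}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{nota}[theorem]{Notation}
\newtheorem{oques}[theorem]{Open Question}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\End}{{\rm End}}
\newenvironment{pf}{\par\noindent{\bf Proof.} }{\hfill\rule{2mm}{2mm}\par\medskip}

\begin{document}

\title{The Automorphism Conjecture Holds for Width $\leq 40$ and Fails for Large Width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Automorphism Conjecture, with exponential decay, for ordered sets of width at most $40$. We then show that the conjecture is false in general: the largest ratio of automorphisms to endomorphisms among $n$-element ordered sets tends to $1$. The conjecture fails even for ordered sets of a fixed, sufficiently large width.
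\end{abstract}

\section{Introduction}

All ordered sets in this paper are finite. An {\bf endomorphism} of an ordered set $P$ is an order-preserving map from $P$ to $P$, and an {\bf automorphism} is a bijective endomorphism. We write $\End(P)$ and $\Aut(P)$ for the sets of these maps, and we let $\rho(P):=|\Aut(P)|/|\End(P)|$. The following question goes back to Rival and Rutkowski (\cite{RR}, Problem 3).

\begin{oques}\label{problem}
{\bf (Automorphism Problem.)} Does $\max_{|P|=n}\rho(P)$ tend to $0$ as $n\to\infty$?
\end{oques}

The {\bf Automorphism Conjecture} predicts that it does. The conjecture is known for lattices \cite{LW}, for series-parallel ordered sets \cite{S05}, for interval orders and ordered sets of dimension $2$ \cite{S21}, and for ordered sets of bounded height that have a least element \cite{Bona}.

Recall that the {\bf width} of $P$ is the largest size of an antichain in $P$. B\'ona and Martin \cite{BM} settled graded ordered sets with at most $4$ elements of each rank. The closest earlier work is by Schr\"oder \cite{S11}, who proved the conjecture for width at most $11$ and noted that the argument reaches width $13$ for graded ordered sets. That proof and its sequel \cite{S23} rely on the classification of finite simple groups. To our knowledge, no larger width had been settled and no counterexample was known.

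We raise $11$ to $40$, and we show that such results cannot hold for every width. In Section \ref{orbsec}, we apply the orbit graphs of \cite{S11} to subgroups of $\Aut(P)$. Section \ref{widthsec} uses them to prove Theorem \ref{width40}: for width at most $40$, the ratio $\rho(P)$ decays exponentially in $|P|$. The classification is not needed. Section \ref{pinsec} constructs ordered sets on which every endomorphism that fixes four suitable elements is an automorphism. From these, Theorem \ref{limit1} in Section \ref{falsesec} answers Question \ref{problem}: the limit exists and equals $1$, even for bounded height. Finally, Theorem \ref{bddwidth} in Section \ref{bddsec} gives a counterexample of bounded width. Throughout, $\lg$ is the logarithm to base $2$.

\section{Orbit Graphs of Subgroups}\label{orbsec}

In this section, $P$ has width at most $40$ and $H$ is a subgroup of $\Aut(P)$. The orbits of $H$ are antichains. We say that an orbit {\bf precedes} another orbit iff some element of the first is below some element of the second. This defines a strict order on the orbits.

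\begin{define}
(Compare with Section 3 of \cite{S11}.) Distinct $H$-orbits $X,Y$ are {\bf adjacent} iff some, but not all, pairs in $X\times Y$ are comparable. The {\bf orbit graph} of $H$ is the resulting graph on the orbits with more than one element.
\end{define}

If $X$ and $Y$ are adjacent, then every $x\in X$ is comparable to some, but not all, elements of $Y$. In particular, neither orbit is a singleton, and the stabilizer $H_x$ is not transitive on $Y$.

\begin{define}
Let $F(H):=\prod_X|X|!$, where $X$ runs through the $H$-orbits. An element $x$ of an $H$-orbit $O$ with $|O|>1$ is {\bf efficient} iff $F(H)/F(H_x)\geq|O|^4$.
\end{define}

Note that $F(H)/F(H_x)=\prod_X\mu_x(X)$, where $\mu_x(X)$ is the multinomial coefficient of the partition of $X$ into $H_x$-orbits. If $H_x$ is not transitive on $X$, then $\mu_x(X)\geq|X|$.

\begin{lem}\label{twonbrs}
Suppose that $H$ has no efficient element and that the orbit $O$ has distinct neighbors $X_1,X_2$ with $|X_1|,|X_2|\geq|O|$. Then $\{O,X_1,X_2\}$ is a component of the orbit graph.
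\end{lem}

\begin{pf}
Let $d:=|O|$ and $x\in O$. First suppose that $H$ is not $2$-transitive on $O$. Then $d\geq3$ and $\mu_x(O)\geq d(d-1)$. If $H_x$ fixes some $y\in X_i$, then $|X_i|\geq d$ forces $H_x=H_y$, so $\mu_x(X_i)=\mu_x(O)\geq\frac32d$. Otherwise, $X_i$ splits into at least two parts, all of size at least $2$, and $\mu_x(X_i)\geq\binom{|X_i|}2\geq\frac32d$. Because $d(d-1)(\frac32d)^2\geq d^4$, the element $x$ is efficient, a contradiction.

Thus $H$ is $2$-transitive on $O$, and the permutation character of $O$ is $\pi_O=1+\chi$ with $\chi$ irreducible of degree $d-1$. The number of $H_x$-orbits in an $H$-orbit $X$ is $\langle\pi_O,\pi_X\rangle=1+\langle\chi,\pi_X\rangle$.

Suppose that $X=X_i$ has more than $d$ elements. Split $X$ according to comparability with $x$, and let $a$ be the size of a smallest part. Double counting gives $da=|X|b$ for an integer $b$ with $1\leq b<d$. Hence $a>b$ and $|X|\neq d+1$. If $a=2$, then $|X|=2d$ and $\mu_x(X)\geq\binom{2d}2\geq d^2$. If $a\geq3$, then $\mu_x(X)\geq\binom{|X|}a\geq\binom{d+2}3\geq d^2$. The other two orbits each contribute a factor of at least $d$, so $x$ is efficient, a contradiction.

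Therefore $|X_1|=|X_2|=d$. Both characters $\pi_{X_i}$ contain $\chi$, so they equal $\pi_O$. If a fourth orbit $Y$ were adjacent to one of our three orbits, then $\pi_Y$ would contain $\chi$. Then $\mu_x(Y)\geq|Y|\geq d$, and again $x$ would be efficient.
\end{pf}

\begin{define}
A {\bf fold} on $V\subseteq P$ is a non-injective endomorphism of $P$ that maps $V$ into $V$ and fixes all other elements. We set $M:=40\cdot21^{80}$.
\end{define}

\begin{lem}\label{fold}
Suppose that $H$ has no efficient element, and let $V$ be the union of the orbits in a component of the orbit graph. Then $|V|\leq M$ and there is a fold on $V$.
\end{lem}

\begin{pf}
Because $2^{22}>40^4$, no orbit has more than $20$ neighbors. By Lemma \ref{twonbrs}, either the component has three vertices, or each of its orbits has at most one neighbor of at least its own size. In the second case there is no cycle, as we see from a smallest orbit on the cycle. Moreover, once the sizes along a path fail to increase, they decrease strictly at all later steps. So paths have at most $80$ vertices. Hence $|V|\leq M$, and the component is a tree or a triangle.

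Choose a representative of each orbit of the component so that adjacent orbits have comparable representatives. For a tree, we choose them one at a time, starting from a root. For a triangle, the three orbits are linearly ordered by precedence, and we choose a chain that meets all three.

Map each element of $V$ to the representative of its orbit and fix all other elements. This map is not injective. It preserves comparabilities between adjacent orbits by the choice of the representatives. It also preserves those between non-adjacent orbits, because such orbits are either completely comparable or completely incomparable.
\end{pf}

\section{The Automorphism Conjecture for Width 40}\label{widthsec}

We now descend through a chain of stabilizers. At each step, either the drop in $F$ pays for the index, or we find a fold.

\begin{prop}\label{autbound}
Let $P$ have $n$ elements and width at most $40$. There are $s\geq0$ pairwise disjoint sets $V_1,\ldots,V_s$, each of size at most $M$ and each carrying a fold, such that $|\Aut(P)|\leq2^{0.995n}(M!)^s$.
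\end{prop}

\begin{pf}
Start with $H=\Aut(P)$ and repeat the following until $H$ is trivial. If $H$ has an efficient element $x$, replace $H$ with $H_x$. The index is at most $(F(H)/F(H_x))^{1/4}$. Otherwise, record a set $V$ from Lemma \ref{fold} and replace $H$ with the pointwise stabilizer of $V$. The index is at most $M!$, and $F$ does not increase.

The recorded sets are disjoint, because each consists of elements moved by the current group. Since $(d!)^{1/d}$ increases with $d$, we obtain
\[
|\Aut(P)|\leq F(\Aut(P))^{1/4}(M!)^s\leq(40!)^{n/160}(M!)^s .
\]
Finally, $\lg(40!)<159.2=160\cdot0.995$.
\end{pf}

The first estimate below uses the maps onto chains from \cite{DRSW}. The second composes automorphisms with local collapses, as is done in \cite{LW,BM}.

\begin{lem}\label{endbound}
In the situation of Proposition \ref{autbound}, we have $|\End(P)|\geq2^{n-40}$ and $|\End(P)|\geq(1+40^{-M})^s|\Aut(P)|$.
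\end{lem}

\begin{pf}
Let $c_0<\cdots<c_h$ be a longest chain. Send the elements of rank $h$ to $c_h$, and send each element of rank $j<h$ to either $c_j$ or $c_{j+1}$. This gives at least $2^{n-40}$ endomorphisms.

For $I\subseteq\{1,\ldots,s\}$, let $f_I$ be the composition of the folds on the $V_i$ with $i\in I$. For $g\in\Aut(P)$, the map $g\circ f_I$ is injective on $V_i$ iff $i\notin I$, so it determines $I$. If $g\circ f_I=g'\circ f_I$, then $g^{-1}g'$ fixes everything outside $\bigcup_{i\in I}V_i$. Because orbits have at most $40$ elements, at most $40^{M|I|}$ automorphisms do so. Hence $|\End(P)|\geq|\Aut(P)|\sum_I40^{-M|I|}$.
\end{pf}

\begin{theorem}\label{width40}
There is a $\lambda<1$ such that $\rho(P)\leq2^{40}\lambda^{|P|}$ for every ordered set $P$ of width at most $40$. In particular, the Automorphism Conjecture holds for these ordered sets.
\end{theorem}

\begin{pf}
Let $n:=|P|$ and $\delta:=0.004/\lg(M!)$. By Proposition \ref{autbound} and Lemma \ref{endbound}, we have $\rho(P)\leq2^{40-0.001n}$ if $s\leq\delta n$, and $\rho(P)\leq(1+40^{-M})^{-\delta n}$ otherwise.
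\end{pf}

\section{Pinned Towers}\label{pinsec}

The building block of our counterexamples is the ordered set from the example that closes Section 9 of \cite{S11}.

\begin{define}
For $k\geq3$, the {\bf piece} $U_k$ consists of four antichains $\{x_1^j,\ldots,x_k^j\}$, $j=1,\ldots,4$, called its {\bf cells}. Its strict comparabilities are $x_i^3<x_i^2$, $x_i^3<x_i^4$, $x_i^1<x_i^4$, and $x_i^1<x_{i'}^2$ for $i\neq i'$.

A {\bf tower} is an ordinal sum $z_0<U^1<z_1<\cdots<U^h<z_h$ of copies $U^g$ of $U_k$ and single elements $z_g$, the {\bf junctions}. Its cells are the cells of its pieces and the sets $\{z_g\}$.
\end{define}

As observed in \cite{S11}, an endomorphism of $U_k$ that maps each cell into itself is an automorphism. Indeed, the three matchings force it to act by the same map of the indices on all four cells, and the remaining relation forces that map to be injective. Conversely, all $k!$ permutations of the indices give automorphisms.

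We use a projective plane to keep the cells in place. Fix $S\geq4$ and a prime $p$ that is large in terms of $S$. In the projective plane over $\mathbb F_p$, choose points $v_1,\ldots,v_S$ on a nondegenerate conic. We call them {\bf hubs}. No three hubs are collinear.

Thus each ordered quadruple of hubs determines affine coordinates in which these hubs are the horizontal point at infinity, the vertical point at infinity, $(0,0)$ and $(1,1)$. Call the lines $y=x$ and $y=x+1$ of all these coordinate systems {\bf reserved}. There are at most $2S^4$ reserved lines, so we can choose a point $q$ on none of them. In particular, $q$ is not a hub.

Let $r:=\lfloor(p+1-S)/(2S+2)\rfloor$. Choose disjoint sets $\Lambda_0,\ldots,\Lambda_S$, each consisting of $2r$ lines that pass through $q$ and contain no hub.

\begin{define}\label{pinned}
Let a finite family of towers be given, each with a {\bf type} in $\{1,\ldots,S\}$. A {\bf pinned set} $\Gamma$ for this family is the ordered set generated as follows.
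\begin{enumerate}
\item Take all points other than $q$ and all lines. Place each point below the lines through it.
\item Split $\Lambda_0$ into $r$ pairs. Below each pair, place a new element, called an {\bf anchor}.
\item Add the towers, placing each tower of type $a$ above $v_a$.
\item Below each cell, place at least two new elements, its {\bf lower pins}. If the tower has type $a$, also place each of these pins below a pair of lines from $\Lambda_a$.
\item Above each cell, place two new elements, its {\bf upper pins}. Also place each of these pins above a pair of anchors.
\end{enumerate}
Different pins must receive different pairs, which is possible if there are at most $\binom r2$ pins. We let $G(\Gamma)$ be the group of maps that act on each piece by a permutation of its indices and fix all other elements.
\end{define}

An element outside a piece is related in the same way to all elements of any one cell of that piece. Hence $G(\Gamma)\subseteq\Aut(\Gamma)$.

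\begin{lem}\label{rigid}
Let $\Gamma$ be a pinned set and let $f\in\End(\Gamma)$.
\begin{enumerate}
\item\label{r1} An interval $[y,y']$ meets at most one tower, and all its elements other than $y,y'$ lie in that tower.
\item\label{r2} If $f$ fixes four hubs, then $f\in G(\Gamma)$.
\item\label{r3} If $f(v_a)\geq v_a$ for $a=1,\ldots,4$, then $f\in G(\Gamma)$.
\item\label{r4} Let $a\neq b$. If $f(v_a)$ and $f(v_b)$ are less than or equal to elements of towers of types $a$ and $b$, respectively, then $f$ fixes $v_a$ and $v_b$.
\end{enumerate}
\end{lem}

\begin{pf}
Points, anchors and lower pins are minimal, while lines and upper pins are maximal. No element is above elements of two different towers. This proves part \ref{r1}.

Two distinct points have their connecting line as their only common upper bound, because no tower element or upper pin is above two points. Two distinct lines that do not meet in $q$ have their common point as their only common lower bound. Likewise, each anchor and each lower pin is the only common lower bound of its two lines, and each upper pin is the only common upper bound of its two anchors. In all these situations, if $f$ fixes the two elements, then it fixes their unique common bound.

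For part \ref{r2}, we use the coordinates of the four fixed hubs and the classical generation of a plane of prime order by a quadrangle. The map $f$ fixes the lines $x=0$, $y=1$, $y=x$ and the line at infinity. So it fixes $(0,1)$ and the point at infinity of $y=x$, and then the line $y=x+1$. If it fixes the line $x=i$, then it fixes, in turn, $(i,i+1)$, the line $y=i+1$, the point $(i+1,i+1)$ and the line $x=i+1$. All points constructed here lie on reserved lines, so none is $q$.

As $p$ is prime, $f$ fixes all horizontal and vertical lines. Hence it fixes all affine points of $\Gamma$, then all lines, then all points of $\Gamma$, and finally all anchors and pins.

Now let $\xi$ belong to a cell $O$. Then $f(\xi)$ is above two lower pins of $O$ and below two upper pins of $O$. So it is neither minimal nor maximal, and it lies in a tower. It follows that $o\leq f(\xi)\leq o'$ for some $o,o'\in O$. Because $O$ is an antichain, $f(\xi)\in O$. Thus $f$ preserves all cells, and $f\in G(\Gamma)$.

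In part \ref{r3}, for distinct $a,b\leq4$, the image of the line $v_av_b$ is an upper bound of $v_a$ and $v_b$. So these six lines are fixed. Hence so are $v_1,\ldots,v_4$, and part \ref{r2} applies.

For part \ref{r4}, let $N_a$ consist of $v_a$, the towers of type $a$ and their lower pins. Then $f(v_a)\in N_a$ and $f(v_b)\in N_b$. An upper bound of an element of $N_a$ lies in $N_a$ or in $\Lambda_a$, or is an upper pin of a tower of type $a$, or is a line through $v_a$. So only the line $v_av_b$ can be a common upper bound of $f(v_a)$ and $f(v_b)$. They do have a common upper bound, namely the image of this line. The only elements of $N_a$ and $N_b$ below this line are $v_a$ and $v_b$.
\end{pf}

\section{The Limit in the Automorphism Problem}\label{falsesec}

We now choose towers so that each type contributes about the same number of automorphisms, while there are few maps between towers of different types. Towers of larger type will have much larger pieces, but far fewer of them.

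\begin{nota}\label{param}
Fix integers $R,S\geq4$. For a large integer $k$ and $a=1,\ldots,S$, let
\[
k_a:=k^{R^a},\quad h_a:=R^{2(S-a)+1},\quad c_a:=R^ak_S/k_a,\quad W_a:=h_ak_a\lg k_a .
\]
Then $L:=c_aW_a=R^{2S+1}k_S\lg k$ does not depend on $a$. From now on, a tower of type $a$ consists of $h_a$ copies of $U_{k_a}$ and their junctions. Elements of pieces are {\bf heavy}, and all other elements are {\bf light}. Asymptotic notation refers to $k\to\infty$ with $R,S$ fixed. The prime $p$ will satisfy $k_S/k=o(p^2)$ and $p^2=o(k_S)$.
\end{nota}

Together, $c_a$ towers of type $a$ have $\Theta(k_S)$ heavy elements and $O(k_S/k)$ cells. They contribute a factor
\begin{equation}\label{group}
(k_a!)^{c_ah_a}=2^{(1-o(1))L}
\end{equation}
to $|G(\Gamma)|$. So a pinned set with at most $c_a$ towers of each type $a$ exists for large $k$. It has $O(k_S)$ elements, of which $o(k_S)$ are light.

\begin{lem}\label{count}
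Let $k$ be large. Consider $g$ consecutive pieces of a tower of type $a$, and prescribe images $y_0\leq\cdots\leq y_g$ in a pinned set for the junctions that enclose them. The number of order-preserving extensions to these pieces is at most
\begin{enumerate}
\item\label{c1} $2^{5gW_a/h_a}$, if $[y_0,y_g]$ meets a tower of type $a$,
\item\label{c2} $2^{20W_a/R}$, otherwise.
\end{enumerate}
\end{lem}

\begin{pf}
The $j$th piece is mapped into $[y_{j-1},y_j]$, so there is only one choice for it if $y_{j-1}=y_j$. We apply part \ref{r1} of Lemma \ref{rigid}. If $[y_0,y_g]$ meets no tower, it has at most two elements. Then there are at most $2^{4k_a}\leq2^{20W_a/R}$ extensions.

Suppose that $[y_0,y_g]$ meets a tower of type $b$. Then it has $O(k_b)$ elements, and the number of choices for each piece is at most
\[
2^{5k_a\lg k_b}=2^{5R^{b-a}W_a/h_a}.
\]
This settles the cases $b=a$ and $b<a$. For $b>a$, note that a chain in $[y_0,y_g]$ has at most $3h_b+3$ elements. So $y_{j-1}\neq y_j$ for at most $4h_b$ indices $j$. The total exponent is then at most $20R^{b-a}W_ah_b/h_a=20R^{a-b}W_a\leq20W_a/R$.
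\end{pf}

\begin{theorem}\label{limit1}
For every sufficiently large $n$, there is an ordered set $P$ with $n$ elements and height less than $10^{79}$ such that $|\End(P)|\leq(1+2^{-n})|\Aut(P)|$. Consequently,
\[
\lim_{n\to\infty}\ \max_{|P|=n}\frac{|\Aut(P)|}{|\End(P)|}=1 .
\]
\end{theorem}

\begin{pf}
Let $R=100$ and $S=20$, and choose a prime $p$ between $\sqrt n/\lg n$ and $2\sqrt n/\lg n$. Take $c_a$ towers of each type $a$. With two lower pins per cell, the number of elements in Definition \ref{pinned} is
\[
n(k)=Ak^{R^S}+O(k^{R^S-1})+n_0 ,
\]
where $A>0$ is a constant and $n_0=O(p^2)$ counts the points, lines and anchors. Choose the largest $k$ with $n(k)\leq n$. Then $k_S=\Theta(n)$, the conditions on $p$ hold, and $n-n(k)=O(n/k)=o(p^2)$. By giving one cell $n-n(k)$ additional lower pins, we obtain a pinned set $P$ with exactly $n$ elements. Its height is $3h_1+2<10^{79}$. By (\ref{group}), $|\Aut(P)|\geq2^{(20-o(1))L}$.

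Let $f\in\End(P)$. Call the type $a$ {\bf active} iff, for some tower of type $a$ with bottom $z$ and top $z'$, the interval $[f(z),f(z')]$ meets a tower of type $a$. In this case, $f(v_a)\leq f(z)$ is less than or equal to an element of a tower of type $a$. By parts \ref{r4} and \ref{r2} of Lemma \ref{rigid}, an endomorphism with at least four active types is an automorphism.

It remains to count the endomorphisms with at most three active types. There are $n^{o(k_S)}=2^{o(L)}$ choices for the images of the light elements, and these images determine the active types. By Lemma \ref{count}, the heavy elements of an active type can then be mapped in at most $2^{5L}$ ways. Those of an inactive type can be mapped in at most $2^{L/5}$ ways. Therefore
\[
|\End(P)\setminus\Aut(P)|\leq2^{(15+17/5+o(1))L}\leq2^{-L}|\Aut(P)|
\]
for large $n$. As $L=\Theta(n\lg n)$, the theorem follows.
\end{pf}

\section{A Counterexample of Bounded Width}\label{bddsec}

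The ordered sets in Theorem \ref{limit1} are very wide. To bound the width, we fix $k$ and arrange copies of finitely many pinned sets in a long array. We will show that deviating from an automorphism always loses more maps than it gains, and that deviations far from the ends of the array must be large.

To prevent shifts along the array, we label it with a word that matches itself poorly. Such words are due to Haeupler and Shahrasbi (see Section 6 of \cite{HS}). We include a proof of the version that we need.

\begin{define}
Let $\omega_1\cdots\omega_N$ be a word and let $J\subseteq\{1,\ldots,N\}$ be an interval. A {\bf self-matching} in $J$ is a strictly increasing map $\phi$ from a subset of $J$ to $J$ such that $\phi(t)\neq t$ and $\omega_{\phi(t)}=\omega_t$ for all $t$ in its domain.
\end{define}

\begin{lem}\label{word}
Let $|\Sigma|=32^{1000}$. For every $N$, there is a word of length $N$ over $\Sigma$ such that every self-matching in every interval $J$ has at most $|J|/1000$ pairs.
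\end{lem}

\begin{pf}
Choose the letters independently and uniformly. Let $E_J$ be the event that the condition fails for $J$, and let $\ell:=|J|$. There are at most $4^\ell$ increasing partial maps on $J$. If such a map has no fixed point, its pairs form a forest. Hence $\Pr(E_J)\leq4^\ell|\Sigma|^{-\ell/1000}=8^{-\ell}$.

The event $E_J$ is independent of the family of events for intervals disjoint from $J$, and $J$ meets at most $\ell\ell'$ intervals of length $\ell'$. With $x_J:=4^{-|J|}$, we have
\[
x_J\prod_{J'\cap J\neq\emptyset}(1-x_{J'})\geq4^{-\ell}\,2^{-2\ell\sum_{\ell'}\ell'4^{-\ell'}}\geq8^{-\ell}\geq\Pr(E_J).
\]
By the Lov\'asz Local Lemma (\cite{AS}, Lemma 5.1.1), these inequalities imply that, with positive probability, no $E_J$ occurs.
\end{pf}

Let $m:=401$ and $X:=(\mathbb Z/m\mathbb Z)^5$. For $x\in X$, let $|x|$ be the sum of the least nonnegative residues of its coordinates. Then $|x+y|\leq|x|+|y|$ and $|x|<5m$. Let $e_1,\ldots,e_5$ be the unit vectors and let $e_0:=0$. For distinct $i,j\in\mathbb Z/3\mathbb Z$, let $\delta(i,j)\in\{1,2\}$ be congruent to $j-i$.

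\begin{define}
A {\bf site} is a triple $\sigma=(i,x,t)\in(\mathbb Z/3\mathbb Z)\times X\times\{1,\ldots,N\}$. We call $i$ its {\bf tube} and $t$ its {\bf depth}. The sites with given $(i,x)$ form a {\bf column}, and those with given $(i,t)$ form a {\bf slice}. We set $(i,x,t)\prec(j,y,u)$ iff one of the following holds.
\begin{enumerate}
\item $i=j$, $t>u$ and $|y-x|\leq t-u$.
\item $i\neq j$ and $t\geq2u+5m+\delta(i,j)$.
\end{enumerate}
For an integer $\ell$ and $0\leq d\leq5$, we write $\sigma[d,\ell]:=(i,x+\ell e_d,t-\ell)$ when this is a site.
\end{define}

\begin{lem}\label{rays}
The relation $\prec$ is a strict order. For $0<\ell<m$, the sites strictly between $\sigma$ and $\sigma[d,\ell]$ are the $\sigma[d,\ell']$ with $0<\ell'<\ell$.
\end{lem}

\begin{pf}
Depth decreases along $\prec$. Transitivity is immediate unless both steps change the tube. In that case, the first and last depths $t,u$ satisfy $t\geq2u+5m+2$, which suffices whatever the tubes are.

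Changing the tube changes the depth by more than $m$. So a site between $\sigma=(i,x,t)$ and $\sigma[d,\ell]$ has the form $(i,y,u)$ with $|y-x|+|x+\ell e_d-y|\leq\ell<m$. No coordinate can wrap around. For $d=0$ we get $y=x$. For $d\geq1$ we get $y=x+\ell'e_d$ with $0\leq\ell'\leq\ell$, and the two depth inequalities force $u=t-\ell'$.
\end{pf}

We use Notation \ref{param} with $R=1000$, $S=3m^5|\Sigma|$ and $p^2=\Theta(k_S/\sqrt k)$. Let $\Gamma_a$ be a pinned set with $c_a$ towers of type $a$ and no other towers. Identify $\{1,\ldots,S\}$ with $(\mathbb Z/3\mathbb Z)\times X\times\Sigma$, and fix a word $\omega$ as in Lemma \ref{word}. The {\bf type} of the site $(i,x,t)$ is $(i,x,\omega_t)$.

\begin{define}
For each site $\sigma$, let $\Gamma_\sigma$ be a copy of $\Gamma_a$, where $a$ is the type of $\sigma$. Let $P_N$ be the disjoint union of the $\Gamma_\sigma$, each with its own order. For $\alpha\in\Gamma_\sigma$ and $\beta\in\Gamma_\tau$ with $\sigma\neq\tau$, we set $\alpha<\beta$ iff both of the following hold.
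\begin{enumerate}
\item $\sigma\prec\tau$.
\item If $\tau=\sigma[d,\ell]$ with $1\leq d\leq4$ and $0<\ell<m$, then $\beta\geq v_d$ in $\Gamma_\tau$.
\end{enumerate}
\end{define}

This relation is transitive. Indeed, let $\alpha<\beta<\gamma$, where the sites of $\alpha$ and $\gamma$ are related as in the second condition. By Lemma \ref{rays}, either $\beta$ is in the site of $\gamma$ and satisfies $\beta\geq v_d$ there, or the second condition applies to $\beta<\gamma$. Either way, $\gamma\geq v_d$.

Each $\Gamma_\sigma$ is convex in $P_N$. Each column gives an ordinal sum of its sets $\Gamma_\sigma$. So the width of $P_N$ and the number of elements of any one depth are at most $Z:=3m^5\max_a|\Gamma_a|=O(k_S)$, independently of $N$. The group $G:=\prod_\sigma G(\Gamma_\sigma)$ fixes all hubs, so it is a subgroup of $\Aut(P_N)$.

\begin{define}
Let $f\in\End(P_N)$. A site $\sigma$ is {\bf steady} iff $f$ maps some element of $\Gamma_\sigma$ into $\Gamma_\sigma$. It is {\bf locked} iff $f$ restricts to an element of $G(\Gamma_\sigma)$, and {\bf loose} otherwise. The set of loose sites is denoted $B(f)$.
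\end{define}

\begin{lem}\label{steady}
Let $f\in\End(P_N)$ and let $C:=1200m^5$.
\begin{enumerate}
\item\label{s1} Suppose that $f$ maps $\Gamma_\sigma$ into itself and that, for each $d\in\{1,\ldots,4\}$, some $\sigma[d,-\ell]$ with $0<\ell<m$ is steady. Then $\sigma$ is locked.
\item\label{s2} At most $|B(f)|/25+C$ sites are both steady and loose.
\end{enumerate}
\end{lem}

\begin{pf}
For part \ref{s1}, choose $\alpha$ such that $\alpha$ and $f(\alpha)$ lie in $\Gamma_{\sigma[d,-\ell]}$. Then $\alpha$ is below the hub $v_d$ of $\Gamma_\sigma$. So $f(\alpha)<f(v_d)\in\Gamma_\sigma$, which means that $f(v_d)\geq v_d$. Now use part \ref{r3} of Lemma \ref{rigid}.

For part \ref{s2}, discard the at most $C$ sites whose depth is at most $200$ or exceeds $N-200$. Each remaining site $\sigma$ has eight {\bf rays}: the sets $\{\sigma[d,-\ell]:1\leq\ell\leq200\}$ for $0\leq d\leq5$, and the sets $\{\sigma[d,\ell]:1\leq\ell\leq200\}$ for $d\in\{0,5\}$.

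Suppose that every ray contains a steady site. For $d\in\{0,5\}$, the image of each element of $\Gamma_\sigma$ lies between elements of the steady sites on the two opposite rays. By Lemma \ref{rays}, its site has the form $\sigma[d,\ell]$ with $|\ell|\leq200$. This holds for both values of $d$, so that site is $\sigma$. By part \ref{s1}, $\sigma$ is locked.

Hence each remaining steady loose site has a ray without steady sites, and such a ray is contained in $B(f)$. Two such rays in the same direction that start at different steady sites are disjoint, since otherwise one would contain the start of the other. So there are at most $8|B(f)|/200$ of these sites.
\end{pf}

\begin{prop}\label{loss}
For all sufficiently large $k$, all $N$ and all sets $B$ of sites, at most $2^{5CL}\,2^{-L|B|/2}\,|G|$ endomorphisms $f$ satisfy $B(f)=B$.
\end{prop}

\begin{pf}
All estimates below are uniform in $N$ and $B$. By (\ref{group}), there are at most $2^{-(1-o(1))L|B|}|G|$ choices for $f$ on the locked sites.

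Split $B$ into {\bf runs}, that is, maximal sets of consecutive sites in a column. For a run of $\ell$ sites, let $J$ consist of its depths and the adjacent depth at each end, where that exists. Then $|J|\leq\ell+2\leq3\ell$. The neighbors of the run in its column are locked, so all images of its elements have depth in $J$.

{\em Step 1: Depths.} For each $\sigma$ in the run, choose the least and the greatest depth of an element of $f[\Gamma_\sigma]$. Let $\Delta_\sigma$ be the number of depths in this range. Because the column is an ordinal sum, the chosen numbers form a monotone sequence of length $2\ell$ in $J$. So there are at most $2^{5\ell}$ choices, and the $\Delta_\sigma$ in the run sum to at most $\ell+|J|-1\leq3\ell$. Altogether, there are at most $2^{5|B|}$ choices, and $\sum_{\sigma\in B}\Delta_\sigma\leq3|B|$.

{\em Step 2: Light elements.} The light elements of $\Gamma_\sigma$ can be mapped in at most $(Z\Delta_\sigma)^{o(k_S)}\leq2^{o(L)\Delta_\sigma}$ ways. This gives $2^{o(L)|B|}$ choices in total. We keep only those choices that come from some $f$ with $B(f)=B$.

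Call $\sigma\in B$ {\bf matched} iff some light element of $\Gamma_\sigma$ is mapped into a site of the same type as $\sigma$. Such a site lies in the column of $\sigma$.

Within one run, let $t_1<\cdots<t_\nu$ be the depths of the matched sites that are not steady, and let $u_1,\ldots,u_\nu\in J$ be the depths of corresponding target sites. Then $u_1\leq\cdots\leq u_\nu$, $u_j\neq t_j$ and $\omega_{u_j}=\omega_{t_j}$. The pairs $(t_j,t_{j+1})$ with $u_j=u_{j+1}$ form a self-matching in $J$. So do the pairs $(t_j,u_j)$ for the remaining indices $j$. Hence $\nu\leq2|J|/1000\leq0.006\ell$. With part \ref{s2} of Lemma \ref{steady}, at most $0.046|B|+C$ sites are matched.

{\em Step 3: Heavy elements.} Consider a tower in $\Gamma_\sigma$, where $\sigma\in B$ has type $a$. The images of its junctions form a chain that visits at most $\Delta_\sigma$ sites.

First take a piece whose two enclosing junctions are mapped into different sites. Their depths differ by some $\eta\geq1$. The piece is mapped into a set of at most $(\eta+1)Z\leq(2Z)^\eta$ elements. So the number of choices for it is at most
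\[
(2Z)^{4k_a\eta}\leq2^{5\eta k_a\lg k_S}\leq2^{5\eta W_a/R},
\]
where we used $k_a\lg k_S=R^{a-S-1}W_a$. Over the tower, these numbers $\eta$ sum to at most $\Delta_\sigma$.

The other pieces form at most $\Delta_\sigma$ groups of consecutive pieces, each mapped into a single $\Gamma_\tau$. We apply Lemma \ref{count} to each group. The groups in case \ref{c2} contribute at most $20W_a/R$ each to the exponent. The groups in case \ref{c1} contribute at most $5W_a$ together, and they occur only if $\sigma$ is matched.

Summing over the $c_a$ towers, the exponent for $\sigma$ is at most $25L\Delta_\sigma/R$, plus $5L$ if $\sigma$ is matched. The exponent for all three steps is therefore at most
\[
L\bigl((0.075+0.23+o(1))|B|+5C\bigr).
\]
Because $1-0.305>1/2$, the claim follows.
\end{pf}

To sum over $B$, we use a graph on the slices. Join $(i,t)$ to $(i,t+1)$. Also join $(i,t)$ to $(j,u)$ when $j\neq i$ and $t=2u+5m+\delta(i,j)$, and call $(j,u)$ the {\bf parent} of $(i,t)$. Every slice of depth at least $5m+3$ has exactly one parent, and all degrees in this graph are at most $5$. A slice is {\bf bad} for $f$ iff it contains a loose site.

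\begin{lem}\label{cascade}
Let $f\in\End(P_N)$ and let $K$ be a component of the graph induced on the bad slices. Then $K$ contains a slice of depth $N$ or a slice of depth at most $6m|K|$.
\end{lem}

\begin{pf}
Assume that $K$ contains no slice of depth $N$.

{\em Case 1: Some element $\xi$ of a slice $(j,u)\in K$ is mapped into another tube.} Let $u'$ be the depth of $f(\xi)$, and let $\tau_s$ be the site of depth $s$ in the column of $\xi$.

Suppose that $u'\leq u$ and $u/2\leq s<u$. If $\tau_s$ were locked, then $f(\xi)$ would be below an element of $\Gamma_{\tau_s}$, giving $u'>2s\geq u$. So all these $\tau_s$ are loose. Next suppose that $u'>u$ and $u<s\leq\min\{2u,N\}$. If $\tau_s$ were locked, we would similarly get $s>2u'>2u$. So all these $\tau_s$ are loose, and our assumption gives $2u<N$. Either way, $|K|\geq u/2$.

{\em Case 2: Every element of a slice in $K$ stays in its tube.} Call an element {\bf raised} iff its image has smaller depth than it does. Let $(i,t)\in K$ have the greatest depth, and let $\sigma=(i,x,t)$ be loose. All sites in the slice $(i,t+1)$ are locked.

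Suppose that no element of $\Gamma_\sigma$ is raised. The image of any element of $\Gamma_\sigma$ is above all of $\Gamma_{\sigma[0,-1]}$ and $\Gamma_{\sigma[5,-1]}$. So its site is some $(i,y,t)$ with $|y-x|\leq1$ and $|y-x+e_5|\leq1$, which forces $y=x$. By part \ref{s1} of Lemma \ref{steady}, $\sigma$ is locked, a contradiction.

Thus we can choose a raised element $\xi$ of least depth in the slices of $K$. Let $(i,t)$ now be its slice, and suppose that it has a parent $(j,u)$. Let $\xi'$ be an element of the parent. Then $\xi<\xi'$, so $f(\xi)\leq f(\xi')$, where $f(\xi)$ lies in tube $i$ at depth less than $t$. If $f(\xi')$ lies in tube $j$ at depth $u'$, then $t>2u'+5m+\delta(i,j)$, so $u'<u$.

In particular, $f(\xi')$ is not in the slice $(j,u)$. So this slice is bad and belongs to $K$. By the hypothesis of this case, $f(\xi')$ does lie in tube $j$, and hence $\xi'$ is raised. This contradicts the choice of $\xi$. Therefore $(i,t)$ has no parent, and $t\leq5m+2$.
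\end{pf}

The last step is a Peierls-type sum over the components.

\begin{theorem}\label{bddwidth}
There are an integer $w$ and a constant $c>0$ such that there are arbitrarily large ordered sets $P$ of width at most $w$ with $\rho(P)\geq c$.
\end{theorem}

\begin{pf}
Fix $k$ so large that Proposition \ref{loss} holds and $\theta:=2^{m^5-L/2}\leq1/50$. Then every $P_N$ has width at most $w:=Z$.

A given set of $s$ bad slices arises from at most $2^{m^5s}$ sets $B$, each with $|B|\geq s$. The set of bad slices is determined by its components. By Proposition \ref{loss},
\[
|\End(P_N)|\leq2^{5CL}|G|\prod_K\bigl(1+\theta^{|K|}\bigr),
\]
where $K$ runs through the connected sets of slices that satisfy the conclusion of Lemma \ref{cascade}.

A connected set of $s$ slices is traced by a walk of fewer than $2s$ steps from any of its members. So a given slice lies in at most $25^s$ such sets, and the product has at most $3(6ms+1)25^s$ factors with $|K|=s$. Consequently,
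\[
|\End(P_N)|\leq2^{5CL}\exp\Bigl(\sum_{s\geq1}3(6ms+1)2^{-s}\Bigr)|\Aut(P_N)| .
\]
The constant does not depend on $N$, and $|P_N|\to\infty$.
\end{pf}

\section{Conclusion}

By Theorems \ref{width40} and \ref{bddwidth}, there is a largest integer $w_0$ such that the Automorphism Conjecture holds for ordered sets of width at most $w_0$, and $w_0\geq40$. We do not know its value. The estimate in Proposition \ref{autbound} stops being useful at width $41$, because $41!>16^{41}$. On the other side, we have made no attempt to reduce the enormous width in Theorem \ref{bddwidth}.

Theorem \ref{limit1} also answers in the negative the question, recorded in \cite{BM}, whether $\rho(P)\leq1/2$ for all $P$ with at least two elements. Its examples have no least element, as \cite{Bona} requires. The least height at which the conjecture fails remains to be determined.

\end{document}
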